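\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb}
\usepackage{tikz}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Fan}{Fan}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Flips connect the plane perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A plane perfect matching pairs up a finite set of points in the plane by disjoint line segments.
A flip exchanges two of these segments for two others.
We prove that any two plane perfect matchings of a point set in general position are joined by a sequence of flips.
This answers a question which goes back to work of Houle, Hurtado, Noy and Rivera-Campo from 2005.
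\end{abstract}

\section{Introduction}

Let $n$ be even, and let $P$ be a set of $n$ points in $\RR^2$, no three on a line.
A \newword{plane perfect matching} of $P$, or \newword{matching} for short, is a set of $n/2$ pairwise disjoint line segments whose endpoints are the points of $P$.
Two matchings differ by a \newword{flip} if each contains exactly two segments which the other does not.
No smaller change is possible, since all but one of the segments of a matching determine the last.
The \newword{flip graph} of $P$ has the matchings as its vertices and the flips as its edges.

Hernando, Hurtado and Noy~\cite{HHN} showed that the flip graph is connected when $P$ is in convex position.
For arbitrary $P$, the basic result uses much larger moves:

\begin{proposition}[Houle, Hurtado, Noy and Rivera-Campo~\cite{HHNR}] \label{prop:cycles}
Any two matchings of $P$ are joined by a sequence of matchings in which the symmetric difference of consecutive terms is a single cycle without crossings.
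\end{proposition}

A flip is the case of a cycle of length four.
Whether flips suffice has remained open; see the survey~\cite{BH} and the recent papers~\cite{ABPS,BMPT}.
To our knowledge, connectivity was not known under any bound on the cycle length which is independent of $n$.
Several neighboring questions have been answered.
If a single step may replace the whole matching by one which does not cross it, then $O(\log n)$ steps are enough~\cite{ABD}.
If the number of points is odd, so that one point is left unmatched, then one can change a single segment at a time~\cite{ABPS}.
Minimizing the number of flips between two given perfect matchings is NP-hard~\cite{BMPT}.

We settle the connectivity question:

\begin{theorem} \label{thm:main}
For every set $P$ of an even number of points in the plane, no three on a line, the flip graph of $P$ is connected.
\end{theorem}

Our method comes from the work of Oh and Speyer~\cite{OS} on weakly separated collections.
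They freeze part of a tiling and induct on the size of the hole which is left.
By induction all fillings of a smaller hole are connected, so to pass from one smaller hole to another it is enough to find one convenient filling of each, differing by a single move.
We argue in this way in Sections~\ref{sec:holes} and~\ref{sec:lemma}.

For matchings, one cannot freeze an arbitrary set of segments (see Section~\ref{sec:consequences}), so we use only convex holes.
To find them, we prolong segments until they cut the plane into convex cells.
Such subdivisions are a standard tool~\cite{BHT}, and rematching points inside their cells is the method of~\cite{ABD,IST}.
The new ingredients are to prolong a segment only after something has run into it, to locate a flip by a weighted count, and to measure progress by the lengths of the prolongations.
The proof does not depend on any of the results quoted above.

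\section{Notation}

We use lower case letters for points and segments, capital letters for sets of points, and calligraphic letters for matchings.
We write $pq$ for a closed segment, $pqr$ for a closed triangle, and $\conv(A)$ for the convex hull of $A$.
We shorten $A \setminus \{p\}$ to $A \setminus p$.
A triangle with vertices in $P$ is \newword{empty} if it contains no other point of $P$.
We write $\M \sim \M'$ if $\M$ and $\M'$ are joined by a sequence of flips.

Two segments with four distinct endpoints in $P$ are either disjoint or cross at a point interior to both.
Which of these happens is unaffected by a small perturbation of $P$.
We may therefore assume that every point outside $P$ lies on at most two of the lines spanned by $P$.

The proof will be by induction on $n$, and we give the inductive hypothesis a name:
\begin{equation}
\text{Every proper subset of $P$ of even size has a connected flip graph.} \tag{H}
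\end{equation}
In Sections~\ref{sec:holes}--\ref{sec:lemma} we take $n \geq 4$.

\section{Holes} \label{sec:holes}

A \newword{hole} of a matching $\M$ is a proper subset $A$ of $P$ such that every segment of $\M$ either has both endpoints in $A$ or is disjoint from $\conv(A)$.
To \newword{refill} the hole is to replace the segments of the first kind by any matching of $A$, keeping the other segments frozen.

\begin{lemma} \label{lem:refill}
Assume \textup{(H)}. If $\M'$ is obtained from $\M$ by refilling a hole, then $\M'$ is a matching and $\M \sim \M'$.
\end{lemma}

\begin{proof}
By (H), the old and new matchings of the hole $A$ are joined by flips.
Every segment used along the way lies in $\conv(A)$, and so misses the frozen segments.
\end{proof}

Every even subset of $P$ has a matching: sort it by a generic linear function and pair consecutive points.
We will also sort by angle.
Let $A \subset P$ have even size and let $v$ be a point of $P$ outside $\conv(A)$.
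Seen from $v$, the set $A$ spans an angle less than $\pi$; list it in angular order as $p_1, \ldots, p_{2k}$.
The segments $p_1p_2$, $p_3p_4$, \ldots\ lie in wedges which meet only at $v$, so they form a matching of $A$.
We call it $\Fan(A,v)$.

A matching is \newword{split} if some line which misses all of its segments has points of $P$ on both sides.

\begin{proposition} \label{prop:split}
Assume \textup{(H)}. If $\M$ and $\M'$ are split, then $\M \sim \M'$.
\end{proposition}

\begin{proof}
If a matching contains an edge $uv$ of the polygon $\conv(P)$, then $P \setminus \{u,v\}$ is a hole.
By Lemma~\ref{lem:refill}, all matchings containing $uv$ are equivalent.

Let $uv$ and $vw$ be consecutive edges of $\conv(P)$, and list $P \setminus v$ in angular order around $v$ as $u = p_1, p_2, \ldots, p_{n-1} = w$.
For odd $i$, put
\[
\N_i = \{ p_1p_2, \ldots, p_{i-2}p_{i-1}, \ vp_i, \ p_{i+1}p_{i+2}, \ldots, p_{n-2}p_{n-1} \}.
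\]
These are matchings, and $\N_i$ and $\N_{i+2}$ differ by a flip.
We have $uv \in \N_1$ and $vw \in \N_{n-1}$.
Going around the polygon, we see that all matchings which contain some edge of $\conv(P)$ are equivalent.

Finally, suppose that a line splits $\M$.
It crosses only two edges of $\conv(P)$, so some edge $e$ lies entirely on one side of it.
The points on that side form a hole of $\M$.
Refill it with $e$ and any matching of its remaining points.
Thus every split matching is equivalent to one containing an edge of $\conv(P)$.
\end{proof}

\section{Ray diagrams} \label{sec:rays}

We make the following choices once, independently of any matching.
Choose a line $\ell$ which has points of $P$ on both sides and passes through no intersection point of two lines spanned by $P$.
In particular, $\ell$ misses $P$.
Let $\Lambda$ consist of $\ell$ and the lines spanned by $P$, so that a point outside $P$ lies on at most two lines of $\Lambda$.
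Choose a closed square $D$ whose interior contains all intersection points of lines of $\Lambda$.
Choose a point $o \in \ell \cap \partial D$ and a linear order on $P$.

Given a matching $\M$, we draw a sequence of closed segments $\rho_0, \rho_1, \rho_2, \ldots$, called \newword{rays}.
Each ray leaves its origin in a prescribed direction.
It ends at the first point, other than the origin, which lies on a segment of $\M$, on an earlier ray, or on $\partial D$.
That point is its \newword{tip}.

The ray $\rho_0$ starts at $o$ and runs along $\ell$ into $D$.
The first time that a ray ends on a segment $s \in \M$, we declare $s$ to be \newword{active} and add two rays to the end of a queue.
They start at the two endpoints of $s$, taken in the chosen order, and prolong $s$ along its line.
We draw the rays in the order of the queue until it is empty.
The union of the rays and the active segments is the \newword{ray diagram} of $\M$.
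An active segment and its two rays together form one straight segment, which we call a \newword{wall}.

No tip lies in $P$, since $\ell$ misses $P$ and no three points of $P$ are collinear.
Also, no two rays have the same tip.
Indeed, suppose that $\rho_i$ and $\rho_j$, with $i<j$, both have tip $z$.
They lie on different lines of $\Lambda$, so $z$ is interior to $D$ and lies on no third line.
Hence $\rho_i$ was stopped by a segment or an earlier ray lying on the line of $\rho_j$.
The only candidates are the segment which $\rho_j$ prolongs and the ray at its other end, and neither contains $z$.

It follows that every ray ends either on $\partial D$, or in the relative interior of exactly one segment or earlier ray.
Inside $D$, the diagram is therefore straight except at tips, where it has the shape of a letter T.
Remove the diagram from the interior of $D$, and call the components \newword{cells}.
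No cell has an interior angle greater than $\pi$, so the cells are open convex polygons.
An inactive segment meets no ray, so it lies in a cell.

Each active segment has two sides.
We call a side \newword{occupied} if some ray, possibly $\rho_0$, ends on the segment from that side.
This refers to the segment itself, and not to the rest of its wall.
Every active segment has one or two occupied sides.

Let $\rho$ be a ray which prolongs a segment $s$ and ends on a segment $t$.
We call $\rho$ \newword{solitary} if
\begin{enumerate}
\item no ray ends on $\rho$,
\item no other ray ends on $t$ from the same side as $\rho$, and
\item only one side of $s$ is occupied.
\end{enumerate}
See the left half of Figure~\ref{fig:solitary}.

\begin{proposition} \label{prop:solitary}
If $\M$ is not split, then its ray diagram has a solitary ray.
\end{proposition}

\begin{proof}
If no segment is active, then $\rho_0$ crosses all of $D$, and $\ell$ splits $\M$.
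Suppose that exactly one segment $s$ is active.
The line of $s$ meets $\ell$ only at the tip of $\rho_0$, so both rays of $s$ reach $\partial D$, and this line misses all other segments.
Moving it slightly towards a side which contains points of $P$ gives a line which splits $\M$.
So there are at least two active segments.

The convex hull of the walls is then a polygon with at least three vertices.
Each vertex is the tip of a ray $\rho_i$ with $i \geq 1$, and does not lie in the relative interior of any wall.
Hence at least three rays end on $\rho_0$ or on $\partial D$.
(This is the usual count of free ends in a contact system of segments; cf.~\cite{FO}.)

We give each ray $\rho_i$ with $i \geq 1$ a weight and a destination.
Its \newword{weight} is the number of occupied sides of the segment which it prolongs.
If $\rho_i$ ends on a ray $\rho_j$ with $j \geq 1$, then $j<i$, and we let its \newword{destination} be that of $\rho_j$.
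Otherwise its destination is the place where it ends: a side of an active segment, or $\rho_0$, or $\partial D$.

Let $k \geq 2$ be the total number of occupied sides.
Each active segment has two rays, so the weights add up to $2k$.
Weight at least $3$ has destination $\rho_0$ or $\partial D$.
Set aside the side on which $\rho_0$ ends.
The other $k-1$ occupied sides receive total weight at most $2k-3 < 2(k-1)$, so one of them receives weight at most $1$.

This side is occupied, so some ray $\rho \neq \rho_0$ ends on it.
Then $\rho$ is the only ray with this destination, which gives conditions 1 and 2.
Its weight is $1$, which gives condition 3.
\end{proof}

\begin{figure}
\centering
\begin{tikzpicture}[scale=0.9,
  pt/.style={circle,fill,inner sep=1.3pt}]
\foreach \dx in {0,8} {
  \begin{scope}[xshift=\dx cm]
  \draw[dashed,->] (0,1.8) -- (0,0.03);
  \draw[dashed] (0,3.2) -- (0,3.8);
  \draw[dashed] (-2.2,0) -- (-3,0);
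  \draw[dashed] (2.2,0) -- (3,0);
  \draw[dashed,->] (3,2.2) -- (0.03,2.6);
  \node[pt,label=right:$a$] at (0,3.2) {};
  \node[pt,label=left:$b$] at (0,1.8) {};
  \node[pt,label=below:$c$] at (-2.2,0) {};
  \node[pt,label=below:$d$] at (2.2,0) {};
  \node[pt] at (-1,0.5) {};
  \node[pt] at (-1.7,1.6) {};
  \node[pt] at (0.7,0.5) {};
  \node[pt] at (1.7,1.2) {};
  \node[below] at (0,0) {$z$};
  \node[left] at (0,0.8) {$\rho$};
  \node at (-2.4,2.4) {$F$};
  \node at (2.6,1.5) {$G$};
  \end{scope}
}
\draw[very thick] (0,3.2) -- (0,1.8);
\draw[very thick] (-2.2,0) -- (2.2,0);
\draw[very thick] (-1,0.5) -- (-1.7,1.6);
\draw[very thick] (0.7,0.5) -- (1.7,1.2);
\node[left] at (0,2.6) {$s$};
\node[below] at (1.1,0) {$t$};
\begin{scope}[xshift=8cm]
\draw[dotted] (0,3.2) -- (0,1.8);
\draw[dotted] (-2.2,0) -- (2.2,0);
\draw[very thick] (-2.2,0) -- (-1,0.5);
\draw[very thick] (0,3.2) -- (-1.7,1.6);
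\draw[very thick] (0,1.8) -- (0.7,0.5);
\draw[very thick] (2.2,0) -- (1.7,1.2);
\end{scope}
\end{tikzpicture}
\caption{A solitary ray $\rho$, and the change made by Lemma~\ref{lem:lift}. Rays are dashed.}
\label{fig:solitary}
\end{figure}

\section{A lemma about flips} \label{sec:lemma}

Let $\rho = bz$ be a solitary ray which prolongs $s = ab$ and ends on $t = cd$.
Let $L$ be the line of $s$.
Call the unoccupied side of $s$ the \newword{left}, and name the endpoints of $t$ so that $c$ is to the left of $L$ and $d$ is to the right.

By conditions 1--3, the whole path from $a$ through $b$ and $z$ to $c$ lies on the boundary of a single cell $F$ to the left of $\rho$.
Similarly, the path from $b$ through $z$ to $d$ lies on the boundary of a cell $G$ to the right of $\rho$.
Being convex, $F$ and $G$ lie on opposite sides of $L$.
Put $X = P \cap F$ and $Y = P \cap G$.
These are the endpoints of the inactive segments in the two open cells, so both sets have even size.

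\begin{lemma} \label{lem:lift}
Assume \textup{(H)}. Then $\M \sim \M'$, where $\M'$ is obtained from $\M$ by replacing $s$, $t$ and the segments in $F$ and $G$ with a matching of $X \cup \{a,c\}$ and a matching of $Y \cup \{b,d\}$.
The relative interior of every new segment lies in $F$ or in $G$.
\end{lemma}

When $X$ and $Y$ are empty, this is the single flip from $\{ab, cd\}$ to $\{ac, bd\}$.
In general we move $t$ towards $b$ one flip at a time, and prepare each flip by refilling a hole.

\begin{proof}
Put $U = X \cup \{a,b,c\}$ and $V = Y \cup \{d\}$.
A point of $\conv(U)$ on the boundary of $F$ is a convex combination of points of $U$ lying on a single edge of $F$.
Two points of $P$ on one edge of a cell must be the endpoints of one active segment.
Applying the same reasoning to $G$, we obtain
\begin{equation} \label{eq:hulls}
\conv(U) \subseteq F \cup s \cup \{c\}, \qquad
\conv(U \setminus c) \subseteq F \cup s, \qquad
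\conv(V \cup \{b\}) \subseteq G \cup \{b,d\}.
\end{equation}
This gives the last sentence of the lemma.
Note also that $\conv(V)$ is strictly to the right of $L$, while $\conv(U)$ is weakly to the left and meets $L$ only in $s$.

Freeze all segments of $\M$ with no endpoint in $U \cup V$.
They are disjoint from the set $K = F \cup G \cup \rho \cup s \cup t$.
By~\eqref{eq:hulls} and the convexity of the cells, $K$ contains $\conv(U)$, $\conv(V)$ and the triangle $T = bcd$.
Every segment which we create will lie in one of these three sets, and so will miss the frozen segments.
Moreover, every point of $P$ in $T$ belongs to $U \cup V$.

Call a segment $uv$ a \newword{bridge} if $u \in (U \cap T) \setminus b$ and $v \in V \cap T$, and $uv$ is disjoint from both $\conv(U \setminus u)$ and $\conv(V \setminus v)$.
Since $T \cap L = \rho$, the point $u$ is strictly to the left of $L$, and $uv$ crosses $L$ at a point of $\rho \setminus b$.
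A matching \newword{belongs to} the bridge $uv$ if it consists of $uv$, a matching of $U \setminus u$, a matching of $V \setminus v$, and the frozen segments.
In such a matching $U \setminus u$ and $V \setminus v$ are holes.
By Lemma~\ref{lem:refill}, all matchings belonging to one bridge are equivalent.

The segment $cd$ is a bridge, and $\M$ belongs to it.
We show that a matching belonging to any bridge $uv$ is equivalent to a matching $\M'$ of the required form.
There are finitely many bridges, and we induct on the area of the triangle $\Delta = buv$.

Among the points of $U \setminus u$ in $\Delta$, let $p$ minimize the angle $\angle vup$.
There is such a point, since $b$ is a candidate.
Among the points of $V \setminus v$ in $\Delta$, if there are any, let $q$ minimize $\angle uvq$.

We claim that either $upv$ is empty, or $q$ exists and $uqv$ is empty.
If $upv$ is not empty, then by the choice of $p$ its interior contains a point of $V$.
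So $q$ exists and $\angle uvq < \angle uvp$, which means that the line of $vq$ separates $u$ from $p$.
If $uqv$ is not empty either, then in the same way the line of $up$ separates $v$ from $q$.
So the segments $up$ and $vq$ cross.
This is impossible, since $up$ is weakly to the left of $L$ and $vq$ is strictly to the right.
This proves the claim, and leaves two cases.

\medskip
\textbf{Case 1:} The triangle $upv$ is empty.
Let $uv$ and $pv$ meet $L$ at $z'$ and $z''$ respectively.

First, every point $y \in U \setminus \{u,p\}$ is separated from $v$ by the line of $up$.
Suppose instead that $y$ is on the same side of this line as $v$.
If $y$ and $p$ are on the same side of the line of $uv$, then $y$ lies inside the angle $\angle vup$ and weakly to the left of $L$.
So $y$ lies in the triangle $uz'b \subseteq \Delta$, contrary to the choice of $p$.
Otherwise $py$ crosses the half-line from $u$ through $v$, at a point weakly to the left of $L$.
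That point lies in both $uv$ and $\conv(U \setminus u)$, contrary to the definition of a bridge.
It follows that $pv$ is disjoint from $\conv(U \setminus p)$, and that $p$ comes first in the angular order of $U \setminus u$ around $u$.

Second, $pv$ is disjoint from $\conv(V \setminus v)$.
If not, then since $v$ lies outside this hull, some segment joining two points of $V \setminus v$ crosses $pv$ and enters the triangle $vz'z''$.
It cannot end in this triangle, because $upv$ is empty.
It cannot leave through $vz'$, because $uv$ is a bridge.
It cannot leave through $z'z''$, because $\conv(V)$ misses $L$.
This is a contradiction.

Now choose a matching belonging to $uv$ in which the hole $U \setminus u$ is filled by $\Fan(U \setminus u, u)$.
The first segment of the fan is $py$, for some point $y$.
Replace
\[
uv \text{ and } py \qquad \text{by} \qquad uy \text{ and } pv.
\]
The segment $uy$ misses the wedges containing the rest of the fan, and it misses $\conv(V)$.
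The segment $pv$ misses $\conv(U \setminus p)$ and $\conv(V \setminus v)$.
So the result is a matching, and we have made a flip.

If $p = b$, then the result matches $U \setminus b = X \cup \{a,c\}$ and $V \cup \{b\} = Y \cup \{b,d\}$ separately, as required.
Otherwise $pv$ is a bridge and the result belongs to it.
The triangle $bpv$ is smaller than $\Delta$, so the inductive hypothesis applies.

\medskip
\textbf{Case 2:} The triangle $uqv$ is empty.
Repeat Case 1, exchanging $(U,u,p)$ with $(V,v,q)$ and left with right.
The only step which is not symmetric concerns the side $z'z''$, where now $z''$ is the point at which $uq$ meets $L$.
This side lies in $\rho \setminus b$, while $\conv(U)$ meets $L$ only in $s$, so the two are again disjoint.
One flip leads to a matching belonging to the bridge $uq$.
The triangle $buq$ is smaller than $\Delta$, so the inductive hypothesis applies here as well.
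\end{proof}

\section{Main result}

Define the \newword{signature} of a matching to be the sequence of lengths
\[
(|\rho_0|, |\rho_1|, |\rho_2|, \ldots)
\]
of the rays in its diagram, followed by zeros.
We order signatures lexicographically.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We induct on $n$.
For $n \leq 2$ there is only one matching, so let $n \geq 4$ and assume (H).
By Proposition~\ref{prop:split}, it suffices to find a split matching in each component of the flip graph.
Fix a component, and let $\M$ be a matching in it with the largest signature.

Suppose that $\M$ is not split.
By Proposition~\ref{prop:solitary} it has a solitary ray, which prolongs some segment $s$ and ends on some segment $t$.
Let $\M' \sim \M$ be the matching given by Lemma~\ref{lem:lift}.
We use two facts about $\M'$:
\begin{itemize}
\item It contains neither $s$ nor $t$, but it contains every other active segment of $\M$.
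\item Its new segments meet the ray diagram of $\M$ only in points of $P$.
\end{itemize}

Write $\rho_j$ and $\rho'_j$ for the rays of $\M$ and $\M'$.
Since $s$ and $t$ are active in $\M$, there is a least $i$ such that $\rho_i$ ends on one of them.
We compare the two constructions up to step $i$.

Let $j \leq i$, and suppose that the two constructions have drawn the same rays and activated the same segments before step $j$.
Then $\rho_j$ and $\rho'_j$ have the same origin and direction.
The ray $\rho_j$ contains no point of $P$ except possibly its origin, so no new segment can stop $\rho'_j$ at or before the tip of $\rho_j$.

If $j<i$, then $\rho_j$ ends on $\partial D$, on an earlier ray, or on an active segment other than $s$ and $t$.
The same obstacle is present for $\M'$.
So $\rho'_j = \rho_j$, and the two constructions agree for one more step.

If $j=i$, then the tip of $\rho_i$ is interior to $s$ or to $t$.
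It lies on no segment of $\M'$, on no earlier ray, and not on $\partial D$.
So $\rho'_i$ is strictly longer than $\rho_i$.

Thus $\M'$ has a larger signature than $\M$, which is a contradiction.
Hence $\M$ is split.
\end{proof}

\section{Consequences of the main result} \label{sec:consequences}

In a flip, each old segment shares an endpoint with each new one.
The four segments therefore form a quadrilateral without crossings, and Theorem~\ref{thm:main} can be read as the sharp form of Proposition~\ref{prop:cycles}: all of the cycles may be taken to have length four.

The theorem also justifies the simplest local procedure for sampling matchings.
For $n \geq 4$, pick two segments uniformly at random, and pick one of the three pairings of their endpoints uniformly at random.
Use this pairing if the result is a matching, and otherwise do nothing.
This Markov chain is symmetric and aperiodic, and it is irreducible by Theorem~\ref{thm:main}.
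We conclude:

\begin{corollary}
From any initial matching, this chain converges to the uniform distribution on the plane perfect matchings of $P$.
\end{corollary}

The theorem of Oh and Speyer~\cite{OS} connects two collections while freezing everything that they share.
The corresponding statement for matchings is false, even with one frozen segment.
Take the vertices of a regular hexagon, together with the endpoints of a short generic segment $e$ through its center.
The hexagon has five matchings.
Three of them use a long diagonal, and so cross $e$.
The other two have no segment in common.
So exactly two matchings of the eight points contain $e$, and every sequence of flips between them must remove $e$ at some stage.

Finally, our argument gives no polynomial bound on the number of flips, since it uses both a lexicographic order and a recursion into holes.
We do not know whether the diameter of the flip graph is polynomial in $n$.

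\end{document}
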